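\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathcal Z}
\newcommand{\D}{\mathcal D}
\newcommand{\Oi}{\mathcal O_\infty}
\newcommand{\QT}{\mathrm{QT}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ep}{\varepsilon}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Automatic equivariant Jiang--Su stability]{Every amenable group action on a $\Z$-stable $C^*$-algebra is equivariantly $\Z$-stable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every action of a countable amenable group on a separable $\Z$-stable $C^*$-algebra absorbs the trivial action on the Jiang--Su algebra $\Z$. The algebra need not be simple, nuclear, exact or unital. Hence $\Z$-stability passes to all crossed products by countable amenable groups, and Szab\'o's conjecture on automatic equivariant $\Z$-stability holds in full. The same is true for $\Oi$ in place of $\Z$, and for amenable actions of exact groups. For compact groups, finite Rokhlin dimension preserves $\Z$-stability without commuting towers, and an action of a compact abelian group is equivariantly $\Z$-stable exactly when its fixed point algebra is $\Z$-stable.
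\end{abstract}

\maketitle

\section{Introduction}

Tensorial absorption of the Jiang--Su algebra $\Z$ is the main regularity property in the structure theory of $C^*$-algebras, and a basic problem is to decide when it passes to crossed products. For $\D=\Z$ or $\D=\Oi$, an action $\alpha$ is \emph{equivariantly $\D$-stable} if it is cocycle conjugate to $\alpha\otimes\id_\D$. The crossed product is then $\D$-stable.

\subsection*{Previous results}
For general $C^*$-algebras, permanence of $\Z$-stability has been proved under freeness assumptions on the action. These are the Rokhlin property \cite{HW}, or finite Rokhlin dimension with commuting towers \cite{HWZ,G14,CFW}. Gardella \cite[Section 4]{G14} asked whether commuting towers are needed for compact groups.

For \emph{simple nuclear} algebras, Szab\'o \cite[Conjecture A]{SzSI} conjectured that no assumption on the action is needed: every action of a countable amenable group on a separable simple nuclear $\Z$-stable algebra should be equivariantly $\Z$-stable. He had proved this for Kirchberg algebras \cite{SzKP}. Finite cases were obtained under restrictions on the traces in \cite{MS,Sato,SzSI,GHV,Wouters}; see also \cite{SW}. The best results to date are the following.
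\begin{itemize}
\item OpenAI \cite{OAI1} proved the conjecture for unital, simple, nuclear, stably finite algebras.
\item Gardella \cite{G26} extended this to amenable actions on unital simple nuclear algebras. For general unital $\Z$-stable algebras he obtained the analogous statement in the uniform tracial ultrapower.
\end{itemize}
The passage from tracial estimates to norm estimates in this line of work uses equivariant property (SI), whose proof depends on simplicity and nuclearity.

\subsection*{New results}
We remove every hypothesis on the algebra except separability.

\begin{main}\label{A}
Let $\D$ be $\Z$ or $\Oi$, let $A$ be a separable $\D$-stable $C^*$-algebra, and let $G$ be a countable discrete group. Suppose that either
\begin{enumerate}
\item $G$ is amenable and $\alpha$ is any action, or cocycle action, of $G$ on $A$; or
\item $G$ is exact and $\alpha$ is an amenable action of $G$ on $A$.
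\end{enumerate}
Then $\alpha$ is equivariantly $\D$-stable. In particular, $A\rtimes_\alpha G$ is $\D$-stable.
\end{main}

Exactness in (2) is automatic when $A$ is unital \cite[Section 3]{OS}. So Theorem~\ref{A} contains the $\Z$-absorption theorems of \cite{OAI1,G26}, and it settles the remaining nonunital case of Szab\'o's conjecture. To my knowledge, its last sentence is new even for a single automorphism of a unital nuclear algebra.

\begin{main}\label{B}
Let $\D$ be $\Z$ or $\Oi$, and let $\alpha$ be a continuous action of a second countable compact group $\Gamma$ on a separable $C^*$-algebra $A$.
\begin{enumerate}
\item If $A$ is unital and $\D$-stable and $\alpha$ has finite Rokhlin dimension, then $\alpha$ is equivariantly $\D$-stable. Hence $A\rtimes_\alpha\Gamma$ and $A^\Gamma$ are $\D$-stable.
\item If $\Gamma$ is abelian, the following are equivalent: $A^\Gamma$ is $\D$-stable; $A\rtimes_\alpha\Gamma$ is $\D$-stable; $\alpha$ is equivariantly $\D$-stable.
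\end{enumerate}
\end{main}

Part (1) answers Gardella's question. Part (2) has the following consequence.

\begin{maincor}\label{C}
Let $\D$ be $\Z$ or $\Oi$. The Toeplitz and Cuntz--Pimsner algebras of any countably generated $C^*$-correspondence over a separable $\D$-stable $C^*$-algebra are $\D$-stable.
\end{maincor}

Theorem~\ref{A} cannot be extended in the obvious directions. Every nonamenable countable group has an action on $\Z$ that is not equivariantly $\Z$-stable \cite{GL}. The gauge action of $\mathbb T^2$ on an irrational rotation algebra has the compact operators as its crossed product, so discreteness cannot be dropped. The analogues for $\mathcal O_2$ and for UHF algebras fail for finite groups; see \cite[Section 5]{G14}.

There is also a consequence for nuclear dimension. According to the preprint \cite{OAI3}, separable nuclear $\Z$-stable algebras have nuclear dimension at most one, and separable algebras of finite nuclear dimension without elementary subquotients are $\Z$-stable. Granting this, Theorem~\ref{A} gives $\dim_{\rm nuc}(A\rtimes G)\le1$ for every action of a countable amenable group on an algebra of the latter kind. None of the proofs below depends on \cite{G26,OAI1,OAI2,OAI3}.

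\subsection*{Method and credit}
Let $B$ be the central sequence algebra of $A$. We must embed $\Z$ in $B^G$. There are three main new ingredients.
\begin{itemize}
\item Proposition~\ref{transport} replaces equivariant property (SI). It produces almost invariant Cuntz subequivalences in tensor powers of an arbitrary algebra. Its proof builds a Fock space from a random colouring of finite sets of tensor factors.
\item Lemma~\ref{plank} produces almost invariant elements that are nonscalar in every irreducible representation. It rests on the fact that a convex set cannot be covered by a few thin planks.
\item Lemmas~\ref{mean} and~\ref{weyl} reduce computations with quasitraces, which need not be linear without exactness, to commutative probability.
\end{itemize}
The Gaussian quadratic forms in Proposition~\ref{gauss}, with coefficients given by the square root of an averaged density operator, are the idea of \cite{OAI1}, as explained in \cite{G26}. The reduction to central amenability weights appears in tracial form in \cite{G26}. For the trivial group our argument reproves the Kirchberg--R\o rdam character criterion, which was asked for in \cite{KR15} and proved in \cite{OAI2}. The route through full orthogonal elements, a full square-zero element and a dimension drop algebra follows those two papers. Theorem~\ref{B}(1) needs only the trivial group case of our argument.

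\section{Preliminaries}

Throughout, $G$ is a countable discrete group. A \emph{$G$-algebra} is a nonzero unital $C^*$-algebra with an action of $G$, always written $\alpha$. Its subalgebras contain the unit, and homomorphisms between unital algebras are unital. We write $B_\infty=\ell^\infty(\mathbb N,B)/c_0(\mathbb N,B)\supseteq B$ and $[N]=\{1,\dots,N\}$. The spaces of states and tracial states are $S(B)$ and $T(B)$.

A pair $(K,\ep)$ always consists of a finite set $K\subseteq G$ and a number $\ep>0$. An element $b$ is \emph{$(K,\ep)$-invariant} if $\|\alpha_k(b)-b\|\le\ep$ for $k\in K$. Given uniformly bounded such elements for all $(K,\ep)$, we \emph{pass to the limit} by taking $K_n\nearrow G$ and $\ep_n\to0$. This gives an element of $(B_\infty)^G$.

An element is \emph{full} if it generates the algebra as an ideal, or equivalently if no irreducible representation kills it. If $a\ge0$ is full in a unital algebra, then so is $(a-\delta)_+$ for small $\delta>0$, and the tracial states are bounded away from zero at $a$. If $p$ is full in a subalgebra that commutes with $x$, then $px$ and $x$ generate the same ideal.

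\subsection{Central sequences}
For a nonzero separable $C^*$-algebra $A$, let
\[F(A)=(A_\infty\cap A')/\{x\in A_\infty: xA=Ax=0\}\]
be Kirchberg's central sequence algebra \cite{Kir}. It is unital. Inner automorphisms act trivially on it, so a cocycle action on $A$ induces an action on $F(A)$. We use the following criterion.

\begin{thm}[{\cite[Theorem 3.7 and Corollary 3.8]{SzSSA}}]\label{criterion}
Let $\D$ be strongly self-absorbing. A cocycle action of a second countable locally compact group on a separable $C^*$-algebra $A$ is equivariantly $\D$-stable if and only if $\D$ embeds unitally in the fixed point algebra of $F(A)$.
\end{thm}

\begin{df}
A $G$-algebra $B$ has \emph{property} (R) if, for every separable invariant subalgebra $D\subseteq B_\infty$ and every separable set $S\subseteq B$, there is an equivariant homomorphism $D\to B$ whose range commutes with $S$.
\end{df}

We use (R) in two ways. First, we can \emph{transfer} countably many elements from $B_\infty$ to $B$, preserving algebraic relations and invariance. Fullness is preserved too, if we put its witnesses in $D$. Second, by induction there are equivariant homomorphisms $d\mapsto d^{(i)}$ from $D$ to $B$, for $i=0,1,2,\dots$, whose ranges commute with each other and with $S$. We call these \emph{copies} of $D$; they need not be injective. If $B$ has (R), then $B$ and $B^G$ have (R) for the trivial group.

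\begin{lemma}\label{reindex}
For a cocycle action of $G$ on a nonzero separable $C^*$-algebra $A$, the $G$-algebra $F(A)$ has {\rm(R)}.
\end{lemma}

\begin{proof}
Let $D_0\subseteq D$ be a countable dense invariant unital $*$-subalgebra over $\mathbb Q[i]$. Represent $d\in D_0$ by a double sequence $(d_{k,n})$ in $A$, bounded by $\|d\|$, which is a central sequence in $n$ for each $k$. Represent a countable dense subset of $S$ by sequences $(s_m)_m$.

Countably many relations describe the operations, the unit and the action on $D_0$. The defect $r_{k,n}$ of each relation satisfies
\[\lim_k\limsup_n\,(\|r_{k,n}a\|+\|ar_{k,n}\|)=0\qquad(a\in A).\]
Fix a dense sequence in $A$. For each $m$, choose $k=k(m)$ and then $n=n(m)$ so that
\[\|r_{k,n}a\|,\quad\|ar_{k,n}\|,\quad\|[d_{k,n},a]\|,\quad\|[d_{k,n},s_m]\|\]
are less than $1/m$ for the first $m$ choices of each of $r,a,d,s$. Then $d\mapsto(d_{k(m),n(m)})_m$ is a contractive equivariant homomorphism $D_0\to F(A)$ whose range commutes with $S$. It extends to $D$.
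\end{proof}

A compact $G$-space $\Omega$ is \emph{amenable} if it has \emph{$(K,\ep)$-weights} for every $(K,\ep)$. These are finitely supported families $(m_g)_{g\in G}$ in $C(\Omega)_+$ with
\[\sum_gm_g=1,\qquad\sum_g|\alpha_k(m_g)-m_{kg}|\le\ep\quad(k\in K).\]
If $G$ is amenable, a point is an amenable $G$-space. The main work is to prove the following theorem.

\begin{thm}\label{abstract}
Let $B$ be a $G$-algebra with {\rm(R)}. Suppose that there is an equivariant homomorphism $C(\Omega)\to B$, where $\Omega$ is a compact metrizable amenable $G$-space.
\begin{enumerate}
\item If $B$ has no characters, then $\Z$ embeds unitally in $B^G$.
\item If $B$ has no quasitraces, then $\Oi$ embeds unitally in $B^G$.
\end{enumerate}
\end{thm}

\subsection{Quasitraces}
By a quasitrace we mean a normalized $2$-quasitrace. The set $\QT(B)$ of these may be empty, in which case conditions on all $\tau\in\QT(B)$ are vacuous. We recall from \cite{BH} that a quasitrace $\tau$ is linear on commutative subalgebras and unitarily invariant. On self-adjoint elements it is monotone and $1$-Lipschitz. The set $J_\tau=\{x:\tau(x^*x)=0\}$ is a closed ideal, and $\tau$ descends to $B/J_\tau$. The algebra $\Z$ has a unique quasitrace $\tau_\Z$ \cite{Haa}. A sequence $\tau_N\in\QT(B)$ and a free ultrafilter $\mathcal U$ define a \emph{limit quasitrace} $\lim_{\mathcal U}\tau_N$ on $B_\infty$. We write $d_\tau(a)=\lim_n\tau(a^{1/n})$, and $\precsim$ for Cuntz subequivalence.

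Suppose that $B$ has (R) and contains $\Z$. Every separable subalgebra $D\subseteq B$ lies in the range of a homomorphism $D\otimes\Z\to B$. So the Cuntz semigroup of $B$ is almost unperforated \cite[Theorem 4.5]{Ror}. By \cite[Proposition 6.2]{ERS}, positive matrices $a,b$ over $B$ therefore satisfy
\begin{equation}\label{comp}
b\text{ full and }d_\tau(a)<d_\tau(b)\text{ for all }\tau\in\QT(B)\quad\Longrightarrow\quad a\precsim b.
\end{equation}

\begin{lemma}\label{uniform}
Suppose that $B$ has {\rm(R)} and contains $\Z$. Let $a\in B_\infty$ be represented by a bounded sequence $(a_N)$ of positive elements.
\begin{enumerate}
\item[(a)] Suppose there is $\gamma>0$ such that, for all large $N$, we have $\tau(a_N)\ge\gamma$ for all $\tau\in\QT(B)$ and $\|\pi(a_N)\|\ge\gamma$ for all irreducible representations $\pi$ of $B$. Then $a$ is full in $B_\infty$.
\item[(b)] If $\tau(a_N)\to0$ uniformly over $\QT(B)$, then $a$ lies in a separable subalgebra of $B_\infty$ all of whose quasitraces vanish at $a$.
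\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\|a_N\|\le1$. Put $f_\eta(t)=((t-\eta)_+/t)^{1/2}$, with $f_\eta(0)=0$.

(a) The element $(a_N-\gamma/2)_+$ is full and has $d_\tau\ge\gamma/2$. Fix $m>2/\gamma$. By \eqref{comp}, $1=\sum_{j\le m}r_j^*(a_N-\gamma/2)_+r_j$ for some $r_j\in B$. The elements $t_j=f_{\gamma/2}(a_N)r_j$ satisfy $\sum t_j^*a_Nt_j=1$ and $\sum t_j^*t_j\le2/\gamma$. Both $m$ and this bound are independent of $N$.

(b) Given $\ep>0$, choose $z\in\Z_+$ of norm one with $d_{\tau_\Z}(z)<\ep$. Since $d_\tau((a_N-\ep)_+)\le\tau(a_N)/\ep$, \eqref{comp} gives $(a_N-\ep)_+\precsim(z-\frac12)_+$ for large $N$. Thus
\[(a_N-2\ep)_+=r_N^*(z-\tfrac12)_+r_N=t_N^*zt_N\]
for some $r_N$, where $t_N=f_{1/2}(z)r_N$ has $\|t_N\|^2\le2$. Any quasitrace on a subalgebra containing $a$, $(t_N)_N$ and $\Z$ then satisfies $\tau(a)\le3\ep$. Let $\ep$ run through a null sequence.
\end{proof}

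Call $v$ \emph{split}, or \emph{split by $a$}, if there is a self-adjoint $a$ with $av=v$ and $va=0$. Then $v^2=0$, and the unitary $\exp(i\pi a)$ conjugates $v$ to $-v$.

\begin{lemma}\label{split}
A state $\varphi$ on a unital $C^*$-algebra $D$ that vanishes on all split elements is a trace.
\end{lemma}

\begin{proof}
Let $b=b^*$ and $d$ be in $D$. If $f_1,f_2$ are continuous functions with disjoint compact supports, then $f_1(b)df_2(b)$ is split. Hence, in $D^{**}$, we have $\varphi(PdQ)=0$ for spectral projections $P,Q$ of $b$ belonging to disjoint compact sets. By regularity the same holds for disjoint Borel sets. So $\varphi(Pd)=\varphi(PdP)=\varphi(dP)$, and therefore $\varphi(bd)=\varphi(db)$.
\end{proof}

\section{Averages of commuting copies}

\emph{From now until the end of Section~\ref{sec:end}, $B$ and $\Omega$ are as in the first two sentences of Theorem~\ref{abstract}.} Passing to a closed invariant subset of $\Omega$, we assume $C(\Omega)\subseteq B$. All copies are chosen to commute with $C(\Omega)$.

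Fix a separable invariant subalgebra $D\subseteq B_\infty$ and copies of it. For $d\in D$, put $\overline d_N=\frac1N\sum_{i=1}^Nd^{(i)}$, and let $\widehat d\in C(S(D))$ be evaluation at $d$. Let $\mathcal C(D)$ be the family of convex sets
\[\tfrac1N\big(S(D/I_1)+\dots+S(D/I_N)\big)\subseteq S(D),\]
where $N\ge1$ and the $I_i$ are proper closed ideals of $D$.

\begin{lemma}\label{mean}\
\begin{enumerate}
\item[(a)] There is an equivariant homomorphism $\mu\colon C(S(D)\times\Omega)\to B_\infty$ that is the identity on $C(\Omega)$ and sends $\widehat d$ to $(\overline d_N)_N$.
\item[(b)] For every limit quasitrace $\tau$, the probability measure $\tau\circ\mu$ is supported on $T(D)\times\Omega$.
\item[(c)] Let $f\in C(S(D))$ be real, and let $(f_N)$ be a self-adjoint lift of $\mu(f)$. If $\lambda\in f(C)$ for every $C\in\mathcal C(D)$, then $\operatorname{dist}(\lambda,\spec\pi(f_N))\to0$ uniformly over the irreducible representations $\pi$ of $B$.
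\end{enumerate}
\end{lemma}

\begin{proof}
(a) The commutator of two averages is $O(1/N)$. So the elements $(\overline d_N)_N$ and $C(\Omega)$ generate a commutative algebra. A character of this algebra determines a state on $D$ and a point of $\Omega$. The resulting continuous equivariant map into $S(D)\times\Omega$ induces $\mu$.

(b) Write $\tau=\lim_{\mathcal U}\tau_N$. Let $v\in D$ be split and $y=v+v^*$. The $y^{(i)}$ commute. Conjugating by a unitary in the $i$th copy shows that $\tau_N(y^{(i)}y^{(j)})=0$ for $i\ne j$. Hence $\tau_N(\overline y_N^{\,2})\le\|y\|^2/N$, and $\widehat y$ vanishes on the support of $\tau\circ\mu$. Apply this also to $iv$, and use Lemma~\ref{split}.

(c) Let $\pi_N$ be irreducible representations of $B$. Choose an irreducible representation of $\pi_N(C^*(D^{(1)},\dots,D^{(N)}))$, and let $D/I_i$ be the image of the $i$th copy in it. These images generate commuting factors, so multiplication is injective on their algebraic tensor product. By minimality of the spatial norm, every product state extends to the $C^*$-algebra they generate.

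Choose $\varphi_i\in S(D/I_i)$ whose average $\varphi^N$ has $f(\varphi^N)=\lambda$. Pull back their product, and extend it to a state $\psi_N$ of $B$ that vanishes on $\ker\pi_N$. Then
\[\psi_N\big(|\overline d_N-\varphi^N(d)|^2\big)\le\|d\|^2/N\qquad(d\in D).\]
For every free ultrafilter $\mathcal U$, the state $(\lim_{\mathcal U}\psi_N)\circ\mu$ on $C(S(D))$ is therefore evaluation at $\lim_{\mathcal U}\varphi^N$. Thus $\psi_N((f_N-\lambda)^2)\to0$, which proves the claim.
\end{proof}

A \emph{kernel} on a compact $G$-space $X$ is a map $L\colon G\times G\to C(X)$ that is positive semidefinite at each point and satisfies $L(g,g)\le1$ and $\alpha_k(L(g,h))=L(kg,kh)$. For a finitely supported family $c=(c_{g,h})$ in $C(X\times\Omega)$, put $(kc)_{kg,kh}=\alpha_k(c_{g,h})$ and
\[|c|_L=\Big(\sum_{g,h,g',h'}\overline{c_{g,h}}\,c_{g',h'}\,L(g,g')\,\overline{L(h,h')}\Big)^{1/2}\in C(X\times\Omega).\]

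\begin{lemma}\label{tensor}
For every $(K,\delta)$ there is $R<\infty$ such that every kernel $L$ admits a finitely supported family $c$ with the following properties.
\begin{enumerate}
\item[(a)] Each $c_{g,h}=\overline{c_{h,g}}$ is a real polynomial in entries of $L$ and real functions on $\Omega$, and $\sum\|c_{g,h}\|\le R$.
\item[(b)] $|kc-c|_L\le3\delta$ for $k\in K$.
\item[(c)] $\inf_gL(g,g)^{1/2}-\delta\le|c|_L\le1+\delta$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $(K,\delta^2)$-weights $(m_g)$ with support $F$. Take a real polynomial $r(t)=\sum_{n\ge1}r_nt^n$ within $\delta|F|^{-1/2}$ of $\sqrt t$ on $[0,1]$. Put
\[c_{g,h}=\sum_nr_n\sum_{\substack{g_1,\dots,g_n\\g_1=g,\ g_n=h}}m_{g_1}L(g_1,g_2)m_{g_2}\cdots L(g_{n-1},g_n)m_{g_n}.\]
Then (a) holds with $R=|F|^2\sum|r_n|$.

At a given point, choose vectors with $\langle\xi_g|\xi_h\rangle=L(g,h)$. For any family $c'$, the number $|c'|_L$ is the Hilbert--Schmidt norm of $\sum c'_{g,h}|\xi_g\rangle\langle\xi_h|$. The families $c$ and $kc$ give the operators $r(\rho)$ and $r(\rho_k)$, where
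\[\rho=\sum_gm_g|\xi_g\rangle\langle\xi_g|,\qquad\rho_k=\sum_g\alpha_k(m_g)|\xi_{kg}\rangle\langle\xi_{kg}|.\]
These are positive contractions of rank at most $|F|$. Hence $\|r(\rho)-\rho^{1/2}\|_2\le\delta$, and likewise for $\rho_k$. The Powers--St\o rmer inequality \cite{PS} gives $\|\rho_k^{1/2}-\rho^{1/2}\|_2^2\le\|\rho_k-\rho\|_1\le\delta^2$ for $k\in K$. This proves (b). Part (c) follows from $\|\rho^{1/2}\|_2^2=\sum m_gL(g,g)$.
\end{proof}

\section{A replacement for equivariant property (SI)}

\begin{lemma}\label{colour}
Let $n\ge2$ and let $\Lambda$ be a nonempty finite set. There is a constant $C$ such that, for every $N$, the subsets $S=\{i_1<\dots<i_n\}$ of $[N]$ have a colouring $S\mapsto\lambda_S\in\Lambda$ with the following property. For all $\lambda\in\Lambda$, all copies of an algebra $D$, and all contractions $z_1,\dots,z_n\in D$,
\[\Big\|\sum_S\big(1_{\{\lambda_S=\lambda\}}-|\Lambda|^{-1}\big)\,z_1^{(i_1)}\cdots z_n^{(i_n)}\Big\|\le CN^{(n+1)/2}.\]
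\end{lemma}

\begin{proof}
Choose the colours independently and uniformly. For $\sigma\in\{\pm1\}^{[N]\times[n]}$, let $P_\lambda(\sigma)$ be the sum above with the scalar $\sigma_{i,l}$ in place of $z_l^{(i)}$. By Hoeffding's inequality, $|P_\lambda(\sigma)|>C_0N^{(n+1)/2}$ has probability at most $2\exp(-2C_0^2N)$. There are $|\Lambda|2^{nN}$ pairs $(\lambda,\sigma)$. So for a suitable $C_0=C_0(n,\Lambda)$, some colouring has $|P_\lambda(\sigma)|\le C_0N^{(n+1)/2}$ for all of them.

Suppose that the $z_l$ are self-adjoint. The elements
\[w(\sigma)=\prod_{i=1}^N2^{-n}\Big(1+\frac1n\sum_{l=1}^n\sigma_{i,l}z_l^{(i)}\Big)\]
are positive and sum to $1$. The sum in the statement equals $n^n\sum_\sigma P_\lambda(\sigma)w(\sigma)$, so its norm is at most $n^nC_0N^{(n+1)/2}$. In general, split each $z_l$ into real and imaginary parts and take $C=(2n)^nC_0$.
\end{proof}

\begin{prop}\label{transport}
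Let $D\subseteq B$ be a separable invariant subalgebra. Let $e,q\in D^G$ be positive contractions with $eq=0$ and $q$ full in $D$. Fix copies of $D$, and put
\[E_N=\prod_{i\in[N]}e^{(i)},\qquad P_{N,S}=\prod_{i\in S}q^{(i)}\prod_{i\in[N]\setminus S}e^{(i)}\quad(S\subseteq[N]).\]
For every $(K,\ep)$ there are $N$ and a $(K,\ep)$-invariant element
\[s\in\sum_{\emptyset\ne S\subseteq[N]}P_{N,S}B\qquad\text{with}\qquad\|s^*s-E_N^2\|\le\ep.\]
In particular, $E_Ns=0$.
\end{prop}

\begin{proof}
The elements $P_{N,S}$, including $P_{N,\emptyset}=E_N$, are pairwise orthogonal. Choose $t_1,\dots,t_r\in qD$ with $\sum t_j^*t_j=1$. Then $\alpha_g(t_j)\in qD$ for all $g$. Put
\[z(g,h)=\sum_j\alpha_g(t_j)^*\alpha_h(t_j).\]
The functions $\widehat{z(g,h)}$ form a kernel on $S(D)$ with diagonal $1$.

Let $\delta>0$, and let $R$ be given by Lemma~\ref{tensor} for $(K,\delta)$. Consider the polynomial
\[p(\zeta)=\sum_{n=1}^Mp_n\zeta^n,\qquad p_n=\frac{1/n}{1+\frac12+\dots+\frac1M},\]
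and set $p_n=0$ for $n\notin[M]$. The partial sums of $\sum\sin(n\theta)/n$ are uniformly bounded. By the maximum principle we can therefore fix $M$ so that $|\im p|\le\delta^2/R^2$ on the closed unit disc. By the Schur product theorem, $L(g,h)=p(\widehat{z(g,h)})$ is a kernel with diagonal $1$. It satisfies
\begin{equation}\label{real}
\|L(g,h)-\overline{L(g,h)}\|\le2\delta^2/R^2.
\end{equation}

\emph{Step 1: $E=(E_N)_N$ commutes with the range of $\mu$.}
Put $y_i=(1-e^{(i)})\prod_{l\in[N]\setminus\{i\}}e^{(l)}$. Then $\sum y_i^2\le\sum y_i\le1$. For $d\in D$ we have
\[[\overline d_N,E_N]=\frac1N\sum_i\big(y_id^{(i)}-d^{(i)}y_i\big).\]
By the Cauchy--Schwarz inequality this has norm at most $2\|d\|/\sqrt N$. Also $E_N$ commutes with $C(\Omega)$.

\emph{Step 2: there are $v_{g,h}\in B_\infty$ with $\alpha_k(v_{g,h})=v_{kg,kh}$ and}
\begin{equation}\label{gram}
v_{g,h}^*v_{g',h'}=\mu\big(L(g,g')L(h,h')\big)E^2.
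\end{equation}
For $2\le n\le2M$, use Lemma~\ref{colour} to colour the $n$-element subsets of $[N]$ by the words in $\Lambda_n=(\{1,2\}\times[r])^n$. If $\lambda\in\Lambda_n$ has $a$ letters of the form $(1,j)$ and $b$ of the form $(2,j)$, put $\beta_\lambda=|\Lambda_n|\,a!\,b!\,p_ap_b$.

For $S=\{i_1<\dots<i_n\}$, let $T_{S,\lambda}(g,h)$ be the product of the following $n$ commuting elements. The $l$th is $\alpha_g(t_j)^{(i_l)}$ if the $l$th letter of $\lambda$ is $(1,j)$, and $\alpha_h(t_j)^{(i_l)}$ if that letter is $(2,j)$. Define
\[v_{g,h,N}=\sum_{2\le|S|\le2M}\big(N^{-|S|}\beta_{\lambda_S}\big)^{1/2}\,T_{S,\lambda_S}(g,h)\,E_N.\]
Clearly $\alpha_k(v_{g,h,N})=v_{kg,kh,N}$. The summand indexed by $S$ lies in $P_{N,S}B$. So cross terms vanish, and
\[v_{g,h,N}^*v_{g',h',N}=E_N\Big[\sum_SN^{-|S|}\beta_{\lambda_S}\,T_{S,\lambda_S}(g,h)^*\,T_{S,\lambda_S}(g',h')\Big]E_N.\]
By Lemma~\ref{colour}, replacing each term in the bracket by its average over all colours changes the bracket by $O(N^{-1/2})$. Here we use $|S|\ge2$. After summing over the indices $j$, the averaged bracket is
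\[\sum_{a,b\in[M]}p_ap_b\,\frac{a!\,b!}{N^{a+b}}\sum_{\substack{S_1\cap S_2=\emptyset\\|S_1|=a,\ |S_2|=b}}\ \prod_{i\in S_1}z(g,g')^{(i)}\prod_{i\in S_2}z(h,h')^{(i)}.\]
This differs from $p\big(\overline{z(g,g')}_N\big)\,p\big(\overline{z(h,h')}_N\big)$ only by the terms with a repeated index $i$, which contribute $O(1/N)$. So the sequences $v_{g,h}=(v_{g,h,N})_N$ are bounded, and Step 1 gives \eqref{gram}.

\emph{Step 3: conclusion.}
For a finitely supported family $c$ in $C(S(D)\times\Omega)$, put $s(c)=\sum v_{g,h}\mu(c_{g,h})$. Then $\alpha_k(s(c))=s(kc)$. By \eqref{real}, \eqref{gram} and Step 1,
\[\big\|s(c)^*s(c)-\mu(|c|_L^2)E^2\big\|\le2\delta^2R^{-2}\Big(\sum\|c_{g,h}\|\Big)^2.\]
Take $c$ from Lemma~\ref{tensor}, and apply this to $c$ and to $kc-c$. We get
\[\|s(c)^*s(c)-E^2\|\le2\delta+3\delta^2,\qquad\|\alpha_k(s(c))-s(c)\|^2\le17\delta^2\quad(k\in K).\]
The element $s(c)$ has a lift whose $N$th term lies in $\sum v_{g,h,N}B$. If $\delta$ is small and $N$ is large, this term is the required $s$.
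\end{proof}

\section{From square-zero elements to the Jiang--Su algebra}

We use the correspondence of \cite{WZ} between completely positive contractive (c.p.c.) order zero maps and homomorphisms from cones. The next lemma is a variant of \cite[Lemma 7.6]{KR14}.

\begin{lemma}\label{merge}
Let $\theta_1,\dots,\theta_N\colon M_2\to B$ be c.p.c.\ order zero maps with commuting ranges and $\sum\theta_i(1)\le1$. There is a c.p.c.\ order zero map $\Theta$ from $M_2$ into the subalgebra generated by their ranges such that $\Theta(1)=\sum\theta_i(1)$, and such that $\Theta(y)z=\theta_i(y)z$ whenever $z\in B$ satisfies $\theta_i(1)z=z$.
\end{lemma}

\begin{proof}
By induction it suffices to treat $N=2$. The tensor square of the unitized cone over $M_2$ consists of the continuous $f\colon[0,1]^2\to M_2\otimes M_2$ with $f(s,0)\in M_2\otimes1$ and $f(0,t)\in1\otimes M_2$. It has a homomorphism $\Pi$ to $B$ with $\Pi(s\,y\otimes1)=\theta_1(y)$ and $\Pi(t\,1\otimes y)=\theta_2(y)$. Let $(u_r)_{r\in[0,1]}$ be a unitary path from $1$ to the flip in $M_2\otimes M_2$, and put
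\[\Theta(y)=\Pi\big((s+t)\,u_{t/(s+t)}(y\otimes1)u_{t/(s+t)}^*\big).\]
This map is completely positive of order zero, and $\Theta(1)=\theta_1(1)+\theta_2(1)\le1$. If $\theta_1(1)z=z$, then $\theta_2(1)z=0$. The difference $\Theta(y)-\theta_1(y)$ comes from a function vanishing at $t=0$. So it lies in the closure of $B\theta_2(1)$ and annihilates $z$. The case $i=2$ is symmetric.
\end{proof}

\begin{prop}\label{drop}
If $B^G$ contains a square-zero element that is full in $B$, then $\Z$ embeds unitally in $B^G$.
\end{prop}

\begin{proof}
After scaling, this element is the image of $t\otimes e_{12}$ under a homomorphism $\Pi\colon C_0(0,1]\otimes M_2\to B^G$. Choose positive contractions $f_1,f_2,f_3\in C_0(0,1]$ with $f_1f_2=f_2$ and $f_2f_3=f_3$, such that $q=\Pi(f_3\otimes e_{11})$ is full in $B$. Put
\[\theta(y)=\Pi(f_2\otimes y),\qquad\theta'(y)=\Pi(f_1\otimes y),\]
and let $a=\theta(1)$, $b=\theta'(1)$ and $e=(1-b)^{1/2}$. Then $eq=ea=0$ and $\theta(e_{11})q=aq=q$. Take a separable invariant $D$ that contains the range of $\Pi$ and in which $q$ is full. We use the notation of Proposition~\ref{transport}.

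For $i\in[N]$, with all products over indices in $[N]$, define
\[\theta_i(y)=\theta(y)^{(i)}\prod_{l<i}(1-a^{(l)})+\theta'(y)^{(i)}\prod_{l<i}(1-b^{(l)})\prod_{l\le N}(1-a^{(l)}).\]
In the $N$th tensor power of the unitized cone, this is a nonnegative scalar function times $y$ in the $i$th factor. So the $\theta_i$ are completely positive order zero maps into $B^G$ with commuting ranges. Telescoping and the identity $(1-a)(1-b)=1-b$ give $\sum\theta_i(1)=1-E_N^2$. If $S\neq\emptyset$ and $i=\min S$, then
\[\theta_i(1)P_{N,S}=\theta_i(e_{11})P_{N,S}=P_{N,S}.\]
Lemma~\ref{merge} gives a c.p.c.\ order zero map $\Theta_N\colon M_2\to B^G$ with $\Theta_N(1)=1-E_N^2$ and $\Theta_N(e_{11})P_{N,S}=P_{N,S}$ for all $S\ne\emptyset$.

Apply Proposition~\ref{transport} and pass to the limit. We obtain a c.p.c.\ order zero map $\Theta\colon M_2\to(B_\infty)^G$ and $s\in(B_\infty)^G$ with
\[s^*s=1-\Theta(1),\qquad\Theta(e_{11})s=s.\]
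In particular $1-\Theta(1)\precsim(\Theta(e_{11})-\frac12)_+$ in $(B_\infty)^G$. By \cite[Proposition 5.1, (ii)$\Rightarrow$(iv)]{RW}, this relation gives a unital homomorphism from the dimension drop algebra $Z_{2,3}$ to $(B_\infty)^G$. Copies of its range give a unital homomorphism $Z_{2,3}^{\otimes\infty}\to B^G$. Finally, $Z_{2,3}^{\otimes\infty}$ is $\Z$-stable by \cite[Theorem 1.1]{DT}, so it contains $\Z$ unitally.
\end{proof}

\begin{lemma}\label{combine}
Suppose that $b=b^*\in B^G$, and that $b_+$ and $b_-$ are full in $B$. If square-zero elements $x_1,\dots,x_n\in B^G$ generate $B$ as an ideal, then $B^G$ contains a square-zero element that is full in $B$.
\end{lemma}

\begin{proof}
Take a separable invariant $D$ in which $b_\pm$ are full, and copies of $D$ commuting with the $x_j$. The $2^n$ products $b_\pm^{(1)}\cdots b_\pm^{(n)}$ are orthogonal, invariant, and full in the algebra generated by the copies. Let $p_1,\dots,p_n$ be $n$ of them. Then $x=\sum p_jx_j$ is invariant and has square zero. The ideal it generates contains $p_jx=p_j^2x_j$, and hence $x_j$.
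\end{proof}

The next statement is essentially the character criterion of \cite{OAI2}. It now has a short proof.

\begin{prop}\label{character}
If $B$ has no characters, then $\Z$ embeds unitally in $B$.
\end{prop}

\begin{proof}
We may take $G$ trivial and $\Omega$ a point. By Lemma~\ref{split}, all states on the quotient of $B$ by the ideal generated by the square-zero elements are tracial. This quotient is commutative, hence zero. So some square-zero elements $x_1,\dots,x_n$ generate the unit ideal of a separable subalgebra $D$. There is then $\delta>0$ with $\max_j\|x_j+I\|\ge\delta$ for every proper closed ideal $I$ of $D$.

Put $y_j=x_j+x_j^*$. Its spectrum in $D/I$ contains $\pm\|x_j+I\|$. Let $C\in\mathcal C(D)$. By the pigeonhole principle, there are $j$ and $\varphi,\psi\in C$ with $\varphi(y_j)-\psi(y_j)\ge2\delta/n$. The function $Q=\sum_j\widehat y_j^{\,2}$ satisfies
\[\tfrac12\big(Q(\varphi)+Q(\psi)\big)-Q\big(\tfrac12(\varphi+\psi)\big)\ge\delta^2/n^2.\]
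So $Q(C)$ is an interval of length at least $\delta^2/n^2$. Thus $f=\cos(2\pi n^2Q/\delta^2)$ takes both values $\pm1$ on every $C\in\mathcal C(D)$. By Lemma~\ref{mean}(c), $(f_N)_+$ and $(f_N)_-$ are full for large $N$. Apply Lemma~\ref{combine} and Proposition~\ref{drop}.
\end{proof}

\section{Almost invariant elements that are large in every quasitrace}

It remains to find an invariant square-zero element that is full in $B$. By Lemma~\ref{uniform}(a), this requires lower bounds in quasitraces and in irreducible representations, independent of $(K,\ep)$. This section deals with quasitraces. We first produce an element whose orbit is commutative modulo every quasitrace.

\begin{lemma}\label{weyl}
Suppose that $B$ contains $\Z$. Let $D\subseteq B$ be separable and invariant, and let $v\in D$ be full in $D$ and split by $a\in D$. Fix copies of $D$, and put $y=v+v^*$,
\[x_M=\sin\Big(M^{-1/2}\sum_{l=1}^My^{(l)}\Big),\qquad H_M=\sum_{l=1}^Ma^{(l)},\qquad x=(x_M)_M\in B_\infty.\]
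Then $\exp(i\pi H_M)$ anticommutes with $x_M$, and $x$ is full in $B_\infty$. Moreover, the orbit of $x$ lies in a separable subalgebra $D_1\subseteq B_\infty$ such that $[\alpha_g(x),\alpha_h(x)]\in J_\tau$ for all $g,h\in G$ and $\tau\in\QT(D_1)$.
\end{lemma}

\begin{proof}
The unitary $\exp(i\pi a^{(l)})$ changes the sign of $y^{(l)}$ and commutes with the other copies. This gives the first assertion.

Put $y_g=\alpha_g(y)$ and $W_g=\big(\prod_{l=1}^M\exp(iM^{-1/2}y_g^{(l)})\big)_M$, so that $\alpha_g(x)=\im W_g$. The multiplicative commutator of $\exp(iM^{-1/2}y_g)$ and $\exp(iM^{-1/2}y_h)$ is within $O(M^{-3/2})$ of the unitary $\exp(-[y_g,y_h]/M)$. Multiplying over the $M$ copies gives
\[W_gW_hW_g^*W_h^*=\mu\big(\exp(-\widehat{[y_g,y_h]})\big).\]
The function on the right equals $1$ on $T(D)$. By Lemma~\ref{mean}(b), the $W_g$ commute modulo $J_\tau$ for every limit quasitrace $\tau$. Hence $\tau(|[\alpha_g(x_M),\alpha_h(x_M)]|^2)\to0$ uniformly over $\tau\in\QT(B)$. Lemma~\ref{uniform}(b), applied for each pair $g,h$, gives $D_1$.

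To prove fullness we apply Lemma~\ref{uniform}(a) to $x_M^2$. Note that $y$ is full in $D$, since $ay=v$. Expand
\[1-2x_M^2=\re\prod_{l=1}^M\big(\cos(2M^{-1/2}y^{(l)})+i\sin(2M^{-1/2}y^{(l)})\big).\]
The terms commute, and the sign changes show that quasitraces vanish on every term containing a sine. Since $\cos(2t/\sqrt M)=\exp(-2t^2/M)+O(M^{-2})$ for bounded $t$, we get
\[\tau(1-2x_M^2)=\tau\big(\exp(-2\,\overline{y^2}_M)\big)+O(1/M).\]
There is $\kappa>0$ with $\varphi(y^2)\ge\kappa$ for all $\varphi\in T(D)$. By Lemma~\ref{mean}(b), for large $M$ we have $\tau(x_M^2)\ge(1-e^{-2\kappa})/3$ for all $\tau\in\QT(B)$.

Choose $\delta>0$ with $(|y|-\delta)_+$ full in $D$. Then $\prod_{l=1}^M(|y^{(l)}|-\delta)_+$ is full in $B$. So in any irreducible representation $\pi$, the joint spectrum of $y^{(1)},\dots,y^{(M)}$ contains a point $(\lambda_l)$ with all $|\lambda_l|\ge\delta$. This joint spectrum is invariant under all sign changes. The numbers $M^{-1/2}\sum\pm\lambda_l$ come within $2\|y\|M^{-1/2}$ of every point of $[-\delta\sqrt M,\delta\sqrt M]$. Hence $\|\pi(x_M)\|\to1$ uniformly in $\pi$.
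\end{proof}

\begin{prop}\label{gauss}
Let $D\subseteq B_\infty$ be separable and invariant. Let $x_0,x_1\in D$ be self-adjoint contractions, and write $x_{g,j}=\alpha_g(x_j)$. Suppose that $x_0$ is full in $D$, that each $x_j$ is unitarily equivalent to $-x_j$ in $D$, and that the $x_{g,j}$ commute modulo $J_\tau$ for every $\tau\in\QT(D)$. Suppose also that one of the following holds.
\begin{enumerate}
\item[(I)] $x_0=x_1$.
\item[(II)] There is a unitary $w\in D^G$ with $wx_jw^*=(-1)^jx_j$. There is also $\kappa>0$ such that, for every $\varphi\in T(D)$, the matrices $V_j=(\varphi(x_{g,j}x_{h,j}))_{g,h}$ satisfy $\kappa V_0\le V_1\le\kappa^{-1}V_0$.
\end{enumerate}
Then there is $\gamma>0$ such that, for every $(K,\ep)$, there is a $(K,\ep)$-invariant self-adjoint contraction $y\in B$ with
\[\tau(y_+)\ge\gamma\quad\text{and}\quad\tau(y_-)\ge\gamma\qquad(\tau\in\QT(B)).\]
In case {\rm(II)}, $y$ can be chosen to anticommute with a unitary in $B^G$.
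\end{prop}

\begin{proof}
If $\QT(B)=\emptyset$, take $y=0$. Otherwise, choose or decrease $\kappa$ so that $0<\kappa\le\frac12$ and $\varphi(x_0^2)\ge\kappa$ for all $\varphi\in T(D)$. Define a real kernel on $S(D)$ by $L(g,h)(\varphi)=\re\varphi(x_{g,0}x_{h,0})$. Since $T(D)$ is invariant, $L(g,g)\ge\kappa$ on $T(D)$ for every $g$.

Take $(K,\ep)$-weights $(m_g)$ with support $F$. Let $0<\delta\le\sqrt\kappa/2$, to be specified at the end. Let $c$ be given by Lemma~\ref{tensor} for $(F,\delta)$ and $L$. It is real and symmetric.

Fix copies of $D$. Let $\mathcal A\subseteq B$ be the invariant subalgebra generated by $C(\Omega)$ and all $x_{g,j}^{(i)}$. For every $\tau\in\QT(B)$, the image of $\mathcal A$ in $B/J_\tau$ is commutative. So $\tau$ is a state on $\mathcal A$, and we may treat elements of $\mathcal A$ as random variables. For $s,t\in G\times\{0,1\}$, suppressing $N$, put
\[X_s=N^{-1/2}\sum_{i=1}^Nx_s^{(i)},\qquad Z_{s,t}=N^{-1}\sum_{i=1}^N\re(x_sx_t)^{(i)}.\]
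Let $c^N_{g,h}\in\mathcal A$ be obtained from the polynomial $c_{g,h}$ by substituting $Z_{(g',0),(h',0)}$ for each $L(g',h')$, with the factors in a fixed order. Define
\[Y_N=\re\sum_{g,h}c^N_{g,h}\big(X_{g,0}X_{h,1}-Z_{(g,0),(h,1)}\big).\]
In case (II), the invariant unitary $U=\prod_{i=1}^Nw^{(i)}$ commutes with $C(\Omega)$ and the $c^N_{g,h}$, and it anticommutes with $Y_N$.

\emph{Step 1: moments.}
For $\varphi\in T(D)$, let $(\xi_s^\varphi)_s$ be a centred real Gaussian family with covariance $\varphi(x_sx_t)$. Let $\lim_{\mathcal U}\tau_N$ be a limit quasitrace, and let $\nu$ be the measure on $T(D)\times\Omega$ given by Lemma~\ref{mean}(b). We claim that, for every polynomial $P$ with coefficients in $C(\Omega)$,
\begin{equation}\label{wick}
\lim_{\mathcal U}\tau_N\big(P((X_s),(Z_{s,t}))\big)=\int\mathbb E\,P\big((\xi^\varphi_s),(\varphi(x_sx_t))\big)\,d\nu.
\end{equation}
Consider a monomial with $n$ factors $X$ and $r$ factors $Z$. Expand it as $N^{-n/2-r}$ times a sum over $n+r$ indices in $[N]$. Group the terms by the partition of the $n+r$ positions that records which indices are equal.

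If some $X$-position is a singleton, conjugation by a unitary in the corresponding copy changes the sign of the term. So $\tau_N$ vanishes on it. Any other partition has at most $n/2+r$ blocks. Equality holds only when the $X$-positions are paired with each other and the $Z$-positions are singletons. A partition with $b$ blocks contributes $O(N^{b-n/2-r})$.

Up to $O(N^{-1/2})$, the value of $\tau_N$ on the monomial is therefore a sum over pairings of the $X$-positions, with each pair $X_s,X_t$ replaced by $Z_{s,t}$. Since $(Z_{s,t})_N$ is the image under $\mu$ of $\varphi\mapsto\re\varphi(x_sx_t)$, Wick's formula gives \eqref{wick}.

\emph{Step 2: estimates.}
Under \eqref{wick}, the elements $Y_N$ and $\alpha_k(Y_N)-Y_N$ correspond to $Y(c)$ and $Y(kc-c)$, where
\[Y(c')=\sum_{g,h}c'_{g,h}\big(\xi^\varphi_{g,0}\xi^\varphi_{h,1}-\mathbb E\,\xi^\varphi_{g,0}\xi^\varphi_{h,1}\big).\]
Let $c'$ be real and symmetric, and fix a point of $T(D)\times\Omega$. In case (I), the variance of $Y(c')$ is $2|c'|_L^2$. In case (II), conjugation by $w$ shows that $\varphi(x_{g,0}x_{h,1})=0$. The variance is then $\langle c',(V_0\otimes V_1)c'\rangle$, while $|c'|_L^2=\langle c',(V_0\otimes V_0)c'\rangle$. In both cases
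\[\kappa|c'|_L^2\le\mathbb E\,Y(c')^2\le\kappa^{-1}|c'|_L^2.\]
After diagonalization, $Y(c')=\sum\lambda_i(\eta_i^2-1)$ with independent standard Gaussians $\eta_i$. The second and fourth moments of $\eta_i^2-1$ are $2$ and $60$. Hence $\mathbb E\,Y(c')^4\le15(\mathbb E\,Y(c')^2)^2$.

On $T(D)\times\Omega$ we have $\sqrt\kappa/2\le|c|_L\le2$. The limit quasitrace in \eqref{wick} was arbitrary. So $\tau(Y_N)\to0$ uniformly over $\QT(B)$, and for large $N$, all $\tau\in\QT(B)$ and all $k\in F$,
\[\tau(Y_N^2)\ge\kappa^2/5,\qquad\tau(Y_N^4)\le250/\kappa^2,\qquad\tau\big((\alpha_k(Y_N)-Y_N)^2\big)\le16\delta^2/\kappa.\]

\emph{Step 3: truncation and averaging.}
By H\"older's inequality,
\[\tau(|Y_N|)\ge\tau(Y_N^2)^{3/2}\,\tau(Y_N^4)^{-1/2}\ge\gamma_1,\]
where $\gamma_1>0$ depends only on $\kappa$. Fix $N$ so large that also $\tau((Y_N)_\pm)\ge\gamma_1/3$ for all $\tau$. Choose $T\ge1$, depending only on $\kappa$, with $250\kappa^{-2}T^{-3}\le\gamma_1/6$. Put $\gamma=\gamma_1/(12T)$ and
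\[y_0=\max(-1,\min(1,Y_N/T)).\]
Since $\min(t,T)\ge t-t^4/T^3$ for $t\ge0$, we have $\tau((y_0)_\pm)\ge2\gamma$. The truncation is $1$-Lipschitz, so $\tau(|\alpha_k(y_0)-y_0|)\le4\delta/\sqrt\kappa$ for $k\in F$.

Put $y=\sum_{g\in F}m_g\alpha_g(y_0)$. The weights are central in $\mathcal A$, so $y$ is a self-adjoint contraction. For the same reason,
\[\alpha_k(y)-y=\sum_g(\alpha_k(m_g)-m_{kg})\,\alpha_{kg}(y_0)\]
has norm at most $\ep$ for $k\in K$. Also $\tau(|y-y_0|)\le4|F|\delta/\sqrt\kappa$. Neither $F$ nor $\gamma$ depends on $\delta$, so we can choose $\delta$ to make this at most $\gamma$. Then $\tau(y_\pm)\ge\gamma$. In case (II), $U$ anticommutes with $y_0$ because the truncation is odd. Since $U$ is invariant and commutes with the weights, it anticommutes with $y$.
\end{proof}

\section{Proof of Theorem~\ref{abstract}}\label{sec:end}

The next lemma deals with the representations that quasitraces do not see.

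\begin{lemma}\label{plank}
Suppose that $B$ contains $\Z$, and let $y\in B$. For every $(K,\ep)$ there is a $(K,\ep)$-invariant positive contraction $z\in B$, commuting with $y$, such that:
\begin{enumerate}
\item[(a)] $\tau(z)\le\ep$ for all $\tau\in\QT(B)$;
\item[(b)] for every irreducible representation $\pi$ of $B$, both $\frac12$ and $1$ are within $\ep$ of $\spec\pi(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the invariant subalgebra generated by $\Z$, and take copies of $D$ commuting with $y$. Choose a positive contraction $a\in\Z$ with $0,1\in\spec(a)$ and $\tau_\Z(a)<\frac14$. Let $|g|\in[0,\infty]$ be the word length with respect to $K\cup K^{-1}$. Fix $R>1/\ep$, and put
\[F=\{g:|g|\le R\},\qquad\eta=\frac1{4|F|^2},\qquad\beta(t)=\big(1-|t-\tfrac12|/\eta\big)_+.\]
Define $f\colon S(D)\to[0,1]$ by
\[f(\varphi)=\max_{g\in G}\,(1-|g|/R)_+\;\beta\big(\varphi(\alpha_g(a))\big).\]
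Only $g\in F$ contribute, so $f$ is continuous. Left multiplication by $k\in K$ changes word length by at most one, so $\|\alpha_k(f)-f\|\le1/R$. A trace on $D$ takes the value $\tau_\Z(a)$ at every $\alpha_g(a)$, so $f$ vanishes on $T(D)$.

We claim that $f(C)=[0,1]$ for every $C\in\mathcal C(D)$. The simple algebra $\alpha_g(\Z)$ embeds in every nonzero quotient of $D$. So there are $\varphi_g^0,\varphi_g^1\in C$ with $\varphi_g^j(\alpha_g(a))=j$. When $g$ is the identity, $f$ equals $1$ at the midpoint of these two states. Now let $(t_g)_{g\in F}$ be independent and uniform on $[0,1]$, and consider
\[\varphi=\frac1{|F|}\sum_{g\in F}\big((1-t_g)\varphi_g^0+t_g\varphi_g^1\big)\in C.\]
For $g\in F$, the number $\varphi(\alpha_g(a))$ is affine in $t_g$ with slope $1/|F|$. So it is within $\eta$ of $\frac12$ with probability at most $2\eta|F|$. Hence $f(\varphi)=0$ with probability at least $1-2\eta|F|^2=\frac12$. Since $C$ is connected, the claim follows.

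Lift $\mu(f)$ to positive contractions $f_N$ in the algebra generated by the copies. By Lemma~\ref{mean}, $z=f_N$ works for large $N$.
\end{proof}

\begin{prop}\label{two}
If $B$ contains $\Z$, there is $b=b^*\in B^G$ such that $b_+$ and $b_-$ are full in $B$.
\end{prop}

\begin{proof}
By Lemma~\ref{split}, $\Z$ contains a nonzero split element. It is full because $\Z$ is simple. Let $x$ be given by Lemma~\ref{weyl}. Then Proposition~\ref{gauss}(I) applies to $x_0=x_1=x$ in a large enough separable invariant subalgebra of $B_\infty$. Let $\gamma$ be the resulting constant.

Fix continuous functions $\beta_0\colon[0,1]\to[0,1]$ and $\beta_1\colon[0,1]\to[-1,1]$ as follows. The function $\beta_0$ is $1$ on $[0,\frac18]$ and $0$ on $[\frac14,1]$. The function $\beta_1$ is $0$ on $[0,\frac14]$, is $-1$ near $\frac12$, and is $1$ near $1$. Given $(K,\ep)$, take $y$ from Proposition~\ref{gauss} and then $z$ from Lemma~\ref{plank}. Put
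\[b=y\beta_0(z)+\beta_1(z).\]
In the commutative algebra generated by $y$ and $z$, we have $b=y$ where $z\le\frac18$, and $b=\beta_1(z)$ where $z\ge\frac14$. So $\tau(b_\pm)\ge\gamma-8\ep$ for all $\tau\in\QT(B)$. For small $\ep$, we also have $\|\pi(b_\pm)\|=1$ for every irreducible representation $\pi$.

Pass to the limit. The limits of $y$ and $z$ are invariant, and hence so is that of $b$. Its positive and negative parts are full in $B_\infty$ by Lemma~\ref{uniform}(a). Transfer it to $B$.
\end{proof}

\begin{prop}\label{square}
If $B$ contains $\Z$, then $B^G$ contains a square-zero element that is full in $B$.
\end{prop}

\begin{proof}
Take a contraction $b$ as in Proposition~\ref{two}. Choose $\delta>0$ so that $q_0=(b_--\delta)_+$ and $q_1=(b_+-\delta)_+$ are full. Put $a=\min(1,b_+/\delta)$ and $e=\min(1,b_-/\delta)$. These four elements are invariant, and
\[aq_1=q_1,\qquad aq_0=0,\qquad eq_0=q_0,\qquad eq_1=0.\]
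No irreducible representation kills $q_1Bq_0$. So finitely many elements $q_1d_jq_0$ generate $B$ as an ideal. Choose orthogonal nonzero positive elements $z_j$ in a copy of $\Z$ that commutes with $b$ and the $d_j$. Then $v=\sum z_jq_1d_jq_0$ is full and split by $a$. Take a separable invariant $D\subseteq B$ containing $b$ and $v$, in which $v,q_0,q_1$ are full. Fix copies $D^{(0)},D^{(1)},\dots$ of it.

\emph{An element that is large in quasitraces.}
Let $x$ and $H_M$ be as in Lemma~\ref{weyl}. They commute with $D^{(0)}$. Put
\[x_j=x\,q_j^{(0)}\quad(j=0,1),\qquad w=\big(\exp(i\pi a^{(0)}H_M)\big)_M\in(B_\infty)^G.\]
We check the hypotheses of Proposition~\ref{gauss}(II), in a large enough separable invariant subalgebra of $B_\infty$ containing $D^{(0)}$.

The element $x_0$ generates the same ideal as $x$, so it is full. The unitary $u=(\exp(i\pi H_M))_M$ conjugates $x_j$ to $-x_j$. Commutation modulo quasitraces follows from Lemma~\ref{weyl}. The unitary $w$ commutes with both $q_j^{(0)}$, and it acts as $1$ on $q_0^{(0)}$ and as $u$ on $q_1^{(0)}$. Hence $wx_jw^*=(-1)^jx_j$.

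Finally, let $\varphi$ be a tracial state, and let $\xi$ be a linear combination of the $\alpha_g(x)$. Then $d\mapsto\varphi(\xi^*\xi\,d^{(0)})$ is a positive trace on $D$. Since $q_j^2$ is full in $D$, there is $\kappa>0$, independent of $\varphi$ and $\xi$, with
\[\kappa\,\varphi(\xi^*\xi)\le\varphi\big(\xi^*\xi\,(q_j^2)^{(0)}\big)\le\varphi(\xi^*\xi)\qquad(j=0,1).\]
This gives $\kappa V_0\le V_1\le\kappa^{-1}V_0$.

For each $(K,\ep)$, Proposition~\ref{gauss} now provides $y$ and a unitary $U\in B^G$ that anticommutes with it. The element $s=Uy_+$ satisfies $s^2=U^2y_-y_+=0$ and $\tau(s^*s)\ge\gamma^2$ for all $\tau\in\QT(B)$.

\emph{An element that is large in irreducible representations.}
Apply Proposition~\ref{transport} to $e$ and $q_1$. We get a $(K,\ep)$-invariant $t$ with $\|t^*t-E_N^2\|\le\ep$ and $E_Nt=0$. Hence
\[\|t^2\|^2=\|t^*(t^*t-E_N^2)t\|\le\ep(1+\ep).\]
The element $E_N$ acts as a unit on the full element $q_0^{(1)}\cdots q_0^{(N)}$. So $\|\pi(t^*t)\|\ge1-\ep$ for every irreducible representation $\pi$.

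Passing to the limit gives square-zero elements $s,t\in(B_\infty)^G$. By Lemma~\ref{uniform}(a), $s^*s+t^*t$ is full in $B_\infty$. Transfer $s$ and $t$ to $B$, and apply Lemma~\ref{combine}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{abstract}]
Part (1) follows from Propositions~\ref{character}, \ref{square} and~\ref{drop}.

For (2), suppose $\QT(B)=\emptyset$. By (1), $B^G$ contains $\Z$. So \eqref{comp} and Lemma~\ref{uniform} apply to both $B$ and $B^G$. Choose orthogonal positive contractions $e_n,q_n\in\Z\subseteq B^G$ with $\|q_n\|=1$ and $\tau_\Z(e_n)\to1$. By Lemma~\ref{uniform}(a), $q=(q_n)$ is full in $B_\infty$. By Lemma~\ref{uniform}(b), $e=(e_n)$ lies in a separable subalgebra of $(B^G)_\infty$ whose quasitraces all vanish at $1-e$.

Transfer $q$ and this subalgebra to $B$, and apply Proposition~\ref{transport} with an algebra $D$ containing their images. For $\tau\in\QT(B^G)$ we have $1-e^{(i)}\in J_\tau$ for all $i$, and hence $\tau(1-E_N^2)=0$ for all $N$. Passing to the limit gives $s\in(B_\infty)^G$ and a positive contraction $E\in(B^G)_\infty$ with $s^*s=E^2$ and $Es=0$.

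By Lemma~\ref{uniform}(b), $s$ and $E$ lie in a separable subalgebra $C\subseteq(B_\infty)^G$ whose quasitraces all satisfy $\tau(E^2)=1$. Such a quasitrace would take the value $2$ at the contraction $ss^*+E^2$. So $C$ has no quasitraces. By (R), neither does $B^G$. Now \eqref{comp} gives $1\oplus1\precsim1$ in $B^G$. Thus the unit of $B^G$ is properly infinite, and $\Oi$ embeds unitally in $B^G$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{A}]
We may assume $A\ne0$. The $G$-algebra $B=F(A)$ has (R) by Lemma~\ref{reindex}, and it contains $\D$ unitally. So it has no characters, and it has no quasitraces if $\D=\Oi$. By Theorems~\ref{abstract} and~\ref{criterion}, it suffices to find $\Omega$. In case (1), take a point.

In case (2), amenability is equivalent to the quasi-central approximation property \cite[Theorem 3.2]{OS}. So there are $\xi_n$ in the unit ball of $\ell^2(G,A)$ such that $\langle\xi_n,\xi_n\rangle\to1$ strictly and
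\[\|a\xi_n-\xi_na\|\to0,\qquad\|(\widetilde\alpha_g(\xi_n)-\xi_n)a\|\to0\qquad(a\in A,\ g\in G).\]
Here $\widetilde\alpha_g(\xi)(h)=\alpha_g(\xi(g^{-1}h))$. These conditions imply that $f\mapsto(\langle\xi_n,f\xi_n\rangle)_n$ defines an equivariant unital positive map $\ell^\infty(G)\to B$.

Since $G$ is exact, it has a compact metrizable amenable $G$-space $\Omega_0$ \cite{Oz}. Composing with the homomorphism $C(\Omega_0)\to\ell^\infty(G)$ given by an orbit, we get an equivariant unital positive map $\Phi\colon C(\Omega_0)\to B$. Let $D$ be generated by its range, and put $\Omega=S(D)$. If $(m_g)$ are $(K,\ep)$-weights on $\Omega_0$, then the functions $\widehat{\Phi(m_g)}$ are $(K,\ep)$-weights on $\Omega$. So $\Omega$ is amenable. The construction in Lemma~\ref{mean}(a), which does not use amenability, gives an equivariant homomorphism $C(S(D))\to B_\infty$. Transfer its range to $B$.
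\end{proof}

We recall from \cite[Sections 3 and 4]{TW} that $\D$-stability of separable $C^*$-algebras is preserved by stable isomorphism, hereditary subalgebras, quotients, extensions and inductive limits. For compact $\Gamma$, the algebra $A^\Gamma$ is the corner of $A\rtimes\Gamma$ belonging to the trivial representation \cite{Ros}.

\begin{proof}[Proof of Theorem~\ref{B}]
(1) Put $B=(A^\Gamma)_\infty\cap A'\subseteq F(A)^\Gamma$. The proof of Lemma~\ref{reindex}, with representatives in $A^\Gamma$, shows that $B$ has (R) for the trivial group. Let $A_{\infty,\alpha}\subseteq A_\infty$ be the image of the sequences on which $\Gamma$ acts continuously. By averaging, its fixed point algebra is $(A^\Gamma)_\infty$.

Finite Rokhlin dimension \cite[Section 2]{G14} means that there are equivariant c.p.c.\ order zero maps $\varphi_0,\dots,\varphi_d\colon C(\Gamma)\to A_{\infty,\alpha}\cap A'$ with $\sum\varphi_j(1)=1$. They induce equivariant c.p.c.\ order zero $A$-bimodule maps
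\[\psi_j\colon C(\Gamma,A)\to A_{\infty,\alpha},\qquad\psi_j(f\otimes a)=\varphi_j(f)a.\]
The function $g\mapsto\alpha_g(a)$ is fixed by the diagonal action. So $\Psi_j(a)=\psi_j(g\mapsto\alpha_g(a))$ defines c.p.c.\ order zero maps $A\to(A^\Gamma)_\infty$. They satisfy $\sum\Psi_j(1)=1$ and
\[\|[\Psi_j(a),b]\|\le\sup_{g\in\Gamma}\|[a,\alpha_g(b)]\|\qquad(a,b\in A).\]
Let $\sigma_n\colon\D\to A$ be an asymptotically central sequence of unital homomorphisms. Orbits are compact, so the maps $\Psi_j\sigma_n$ asymptotically commute with $A$. Lift them by the Choi--Effros theorem, and for each $n$ take a sufficiently late coordinate. This gives c.p.c.\ order zero maps $\theta_j\colon\D\to B$ with $\sum\theta_j(1)=1$.

If $\chi$ were a character of $B$, each $\chi\theta_j$ would have order zero. It would then vanish, since $\D$ has no characters. This contradicts $\chi(1)=1$. Now let $\D=\Oi$, and let $s_1,s_2\in\Oi$ be isometries with orthogonal ranges. Then $\theta_j(s_i)^*\theta_j(s_i)=\theta_j(1)^2$, while the two elements $\theta_j(s_i)\theta_j(s_i)^*$ are orthogonal with sum at most $\theta_j(1)^2$. So every $\tau\in\QT(B)$ would have $\theta_j(1)\in J_\tau$ for all $j$, which is impossible. Apply Theorem~\ref{abstract} for the trivial group, and then Theorem~\ref{criterion}.

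(2) Equivariant $\D$-stability implies $\D$-stability of $A\rtimes\Gamma$, which implies that of $A^\Gamma$. Suppose that $A^\Gamma$ is $\D$-stable. The minimal projections of $C^*(\Gamma)$ sum strictly to $1$ in the multiplier algebra of $A\rtimes\Gamma$. The dual action permutes them transitively, so each cuts out a corner isomorphic to $A^\Gamma$. The ideals generated by these corners are stably isomorphic to $A^\Gamma$ and have dense sum. By the permanence properties above, $A\rtimes\Gamma$ is $\D$-stable.

By Theorem~\ref{A}, the dual action of the countable abelian group $\widehat\Gamma$ is equivariantly $\D$-stable. Cocycle conjugate actions have conjugate duals, so the double dual action is equivariantly $\D$-stable too. By Takai duality, this action is $\alpha\otimes\operatorname{Ad}\rho$ on $A\otimes\mathcal K(L^2(\Gamma))$, where $\rho$ is the regular representation. Compression by the invariant projection onto the constant functions gives an equivariant unital homomorphism $F(A\otimes\mathcal K(L^2(\Gamma)))\to F(A)$. By Theorem~\ref{criterion}, $\alpha$ is equivariantly $\D$-stable.
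\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Let $X$ be the correspondence and $A$ its coefficient algebra. The fixed point algebra of the gauge action on the Toeplitz algebra $\mathcal T_X$ is an inductive limit of iterated extensions of the algebras $\mathcal K(X^{\otimes n})$, $n\ge0$ \cite[Section 5]{Kat}. Each of these is Morita equivalent to an ideal of $A$. So the fixed point algebra is $\D$-stable. By Theorem~\ref{B}(2), $\mathcal T_X$ is $\D$-stable, and so is its quotient $\mathcal O_X$.
\end{proof}

\end{document}
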